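% Claude. Autonomous unpublished manuscript
\input amstex
\magnification=\magstep1
\documentstyle{amsppt}
\NoRunningHeads
\def\tr{\operatorname{tr}}
\def\Ln{\operatorname{Ln}}
\def\EE{\bold{E}\thinspace}

\topmatter
\title Asano contractions near the boundary of stability \endtitle
\abstract Let $f$ be a multi-affine polynomial in $n$ pairs of variables, with complex coefficients and no zeros in the open unit polydisc. We show that the Asano contraction of $f$ can be approximated within relative error $\epsilon$, at distance $\delta$ from the boundary of its zero-free disc, by a randomized algorithm in $\epsilon^{-3}(n/\delta)^{O(\ln (1/\delta))}$ time. The interpolation method takes time exponential in $1/\delta$. The main ingredient is a formula that writes every such contraction as a sum without cancellation. We obtain quasi-polynomial algorithms that find all roots of a mixed characteristic polynomial and round the associated interlacing family, both within an inverse polynomial error. We also obtain a classical quasi-polynomial algorithm for the partition function and the ground energy of every Suzuki - Fisher Hamiltonian, including those with a sign problem, which were proposed as candidates for quantum advantage.
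\endabstract
\endtopmatter

\document

\head 1. Introduction and main results \endhead

T. Asano \cite{As70} invented his contraction of polynomials in order to extend the Lee - Yang circle theorem to quantum ferromagnets. The contraction preserves the absence of zeros in the unit polydisc, while it can turn a polynomial that is easy to evaluate into one that is $\#P$-hard to evaluate. It explains the location of the zeros of many partition functions \cite{Ru71}, \cite{SF71}. After a change of variables, it also explains why the mixed characteristic polynomial of Marcus, Spielman and Srivastava \cite{M+15} has real roots. Barvinok \cite{Ba19} used stability results of this kind to approximate mixed discriminants and sums of powers of principal minors at a fixed distance from the zeros.

Several basic questions require coming much closer to the zeros. One is to locate the roots of the mixed characteristic polynomial, a motivation mentioned in \cite{Ba19}. Another is to compute the ground energy of a quantum ferromagnet as the external field vanishes. We prove that Asano contractions can be approximated in quasi-polynomial time at an inverse polynomial distance from the zeros, with no assumption on the signs or arguments of the coefficients. This puts both problems in randomized quasi-polynomial time.

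\subhead (1.1) Definitions and examples \endsubhead Let ${\Bbb D}=\{z \in {\Bbb C}: |z|<1\}$ be the open unit disc. A polynomial is {\it multi-affine} if it has degree at most 1 in each variable. We call a multi-affine polynomial {\it stable} if it does not vanish when all variables lie in ${\Bbb D}$. We write $z^S=\prod_{j \in S} z_j$. For a multi-affine polynomial
$$f(z_1, w_1, \ldots, z_n, w_n)=\sum_{S, T \subset \{1, \ldots, n\}} a_{S,T}\, z^S w^T$$
in $n$ pairs of variables, we define its {\it contraction} by
$$F_f(t)=\sum_{S \subset \{1, \ldots, n\}} a_{S,S}\, t^{|S|}.$$
If $f$ is stable then $F_f(t) \ne 0$ for $t \in {\Bbb D}$. This is Asano's lemma, and we recall its proof in Section 3. By $\ln \bigl(F_f(t)/F_f(0)\bigr)$ we mean the holomorphic branch in ${\Bbb D}$ that vanishes at $0$. Note that $F_f(0)=f(0)$.

In applications, $f$ is a product of simple polynomials in disjoint sets of variables. Then $F_f(1)$ is the value of a tensor network, whose nodes are the factors of $f$ and whose edges are the pairs $(z_j, w_j)$. In that language, stable polynomials are called Lee - Yang tensors \cite{W+26}. We consider three examples.

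The {\it Schur product} of multi-affine polynomials $f_k(x)=\sum_S a_k(S) x^S$, $k=1, \ldots, m$, is
$$\left(f_1 \ast \cdots \ast f_m\right)(x)=\sum_{S \subset \{1, \ldots, n\}} a_1(S) \cdots a_m(S)\, x^S.$$
Special cases are the partition function of the ferromagnetic Ising model in a complex field and the sum
$$\sum_{S \subset \{1, \ldots, n\}} \left(\det B_S\right)^m \tag1.1.1$$
of powers of the principal minors of a matrix $B$, studied in \cite{Ba19}.

Next, let $\mu$ be a probability distribution on the $m$-subsets of $\{1, \ldots, n\}$. It is {\it strongly Rayleigh} if its generating polynomial $g(u)=\sum_S \mu(S) u^S$ does not vanish when $\Re u_1, \ldots, \Re u_n >0$. Given $d \times d$ Hermitian positive semidefinite matrices $R_1, \ldots, R_n$ of rank at most 1, we define the {\it expected characteristic polynomial}
$$p(x)=\sum_S \mu(S) \det\Bigl(xI - \sum_{j \in S} R_j\Bigr). \tag1.1.2$$
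Its roots are real \cite{M+15}, \cite{AO14}. If $\mu$ picks one element from each of $m$ disjoint blocks independently, then $p$ is the mixed characteristic polynomial of the expectations of the $m$ chosen matrices (Theorem 4.1 of \cite{M+15}). Its coefficients are then sums of mixed discriminants, taken with alternating signs.

Finally, let $\sigma_j^x, \sigma_j^y, \sigma_j^z$ be the Pauli matrices acting on the $j$-th factor (qubit) of $({\Bbb C}^2)^{\otimes n}$, where $\sigma^z=\operatorname{diag}(1,-1)$. A {\it Suzuki - Fisher Hamiltonian} is an operator
$$H=-\sum_{j<k} \Bigl( J_{jk} \sigma_j^z \sigma_k^z + \sum_{a, b \in \{x, y\}} K_{jk}^{ab} \sigma_j^a \sigma_k^b \Bigr) - \sum_{j} \sum_{a \in \{x, y, z\}} h_j^a \sigma_j^a \tag1.1.3$$
with real coefficients, such that $h_j^z \geq 0$ and the operator norm of the $2 \times 2$ matrix $K_{jk}$ is at most $J_{jk}$ for all $j$ and $k$.

\subhead (1.2) Computational complexity \endsubhead The interpolation method \cite{Ba16} replaces $\ln F_f(t)$ by its Taylor polynomial at $0$. For $|t| \leq 1-\delta$ and error $\epsilon$, it runs in
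$$n^{O\left(\delta^{-1} \ln (n/\epsilon \delta)\right)}$$
time. For networks of bounded degree, the techniques of \cite{PR17} and \cite{L+19} remove the logarithm from the exponent, but not the dependence on $1/\delta$. Thus for $\delta=1/n$ these bounds are no better than direct enumeration.

Markov chains can reach the boundary when the weights are non-negative. This was done for the Ising model by Jerrum and Sinclair \cite{JS93} and for some quantum ferromagnets by Bravyi and Gosset \cite{BG17}. Recently, Chen and Liu \cite{CL26} found fully polynomial randomized approximation schemes for the mixed discriminant of positive semidefinite matrices and for Quantum Max-Cut on bipartite graphs. These methods do not apply to sums with cancellation, such as (1.1.1) for a complex matrix, or (1.1.2) near its roots.

Anari, Oveis Gharan, Saberi and Srivastava \cite{A+18} approximate the largest root of (1.1.2) from its leading coefficients. For a fixed relative error, they round the associated interlacing family in time exponential in about $n^{1/3}$. They also show that a polylogarithmic number of leading coefficients does not determine the largest root of a real-rooted polynomial within an inverse polynomial error. Polynomial time algorithms for Kadison - Singer partitions were found recently by other means, see \cite{EJ26} and \cite{J+26}.

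Harrow, Mehraban and Soleimanifar \cite{H+20} asked whether quantum systems that satisfy a Lee - Yang theorem are computationally easy. Bravyi, Gosset, Liu and Wong \cite{B+26} gave a polynomial time {\it quantum} algorithm for the ground energy of (1.1.3), see also Rayudu and Takahashi \cite{RT26}. Since this class contains models with a sign problem, \cite{B+26} proposes it as a source of quantum advantage and asks whether fast classical algorithms exist. (The bibliography of \cite{Ho26} lists a preprint on stability-preserving semigroups and classical ground-state computation, which we have not seen.)

Our first result says that stability always allows one to get rid of cancellation.

\proclaim{(1.3) Theorem} Let $f$ be a stable polynomial in $n$ pairs of variables and let $0<t<1$. Then there is a set ${\Cal P} \subset {\Bbb D}^{2n}$ of $2^n$ points such that
$$F_g(t)=2^{-n} \sum_{x \in {\Cal P}} g(x)$$
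for every multi-affine polynomial $g$ in the same variables, and such that $f(x)/F_f(t)$ is a positive real number for every $x \in {\Cal P}$.
\endproclaim

The set ${\Cal P}$ has to be adapted to $f$. For instance, the points with $z_j=w_j=\pm \sqrt{t}$ always have the first property. However, $f=\prod_j (1+iz_j)(1+iw_j)$ has absolute value $(1+t)^n$ at each of them, while $F_f(t)=(1-t)^n$. For polynomials with real coefficients, these particular points do work, as is shown in \cite{W+26}.

To construct ${\Cal P}$, we need to know contractions of restrictions of $f$, so Theorem 1.3 is not yet an algorithm. It does allow us to turn rough approximations into accurate ones by random sampling. Polynomial extrapolation does the opposite: it turns accurate approximations into rough ones that are closer to the boundary by a constant factor. Alternating the two steps $O(\ln (1/\delta))$ times, we obtain our main result.

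We count as one step an evaluation of an input polynomial, an arithmetic operation, a comparison, an evaluation of an elementary function, or the choice of a uniform random number in an interval. For explicit rational input, the bounds below also hold for bit operations, up to a polynomial factor, see Section 4.4. Throughout the paper, $0< \epsilon, \delta \leq 1/2$, the constants in the ``$O$" notation are absolute, and a randomized algorithm is required to succeed with probability at least $3/4$.

\proclaim{(1.4) Theorem} There is a randomized algorithm which, given an oracle for the values of a stable polynomial $f$ in $n$ pairs of variables and a complex number $t$ with $|t| \leq 1-\delta$, approximates $\ln \bigl(F_f(t)/F_f(0)\bigr)$ within an additive error $\epsilon$ in
$$\epsilon^{-3} \left({n \over \delta}\right)^{O(\ln (1/\delta))}$$
steps.
\endproclaim

The running time is polynomial if $\delta$ is fixed and quasi-polynomial if $\delta \geq n^{-O(1)}$. We do not know whether it can be made polynomial in both $n$ and $1/\delta$. In the oracle model, randomness cannot be avoided.

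\proclaim{(1.5) Theorem} There is an absolute constant $c>0$ with the following property. Let $n \geq 4$. A deterministic algorithm that approximates $F_f(1-1/n)$ within a relative error $c/(n \ln n)$, for every stable $f$ in $n$ pairs of variables given by an oracle, makes more than $2^{n-1}$ evaluations in the worst case.
\endproclaim

We now return to the three examples.

\proclaim{(1.6) Theorem} Given oracles for stable polynomials $f_1, \ldots, f_m$ in $n$ variables and a point $x$ with $|x_1|, \ldots, |x_n| \leq 1-\delta$, a randomized algorithm approximates $\left(f_1 \ast \cdots \ast f_m\right)(x)$ within a relative error $\epsilon$ in $\epsilon^{-3}(mn/\delta)^{O(\ln (m/\delta))}$ steps. The same bound holds for the sum (1.1.1), where $B$ is any $n \times n$ complex matrix of operator norm at most $1-\delta$.
\endproclaim

In \cite{Ba19}, a quasi-polynomial bound for (1.1.1) is obtained when $\delta$ and $m$ are fixed. Here $1/\delta$ and $m$ may grow polynomially with $n$. One cannot take $\delta=0$ in the first statement of the theorem: on the unit circle, approximating the Ising partition function is $\#P$-hard in general \cite{B+22}.

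\proclaim{(1.7) Theorem} Let $\mu$ be a strongly Rayleigh distribution, given by an oracle for its generating polynomial, and suppose that $R_1+ \ldots + R_n$ has operator norm at most $1$. Let $\lambda_1 \geq \ldots \geq \lambda_d$ be the roots of (1.1.2) and let $N=nd/\epsilon$. In $N^{O(\ln N)}$ steps, a randomized algorithm
\roster
\item approximates each of $\lambda_1, \ldots, \lambda_d$ within an additive error $\epsilon$;
\item for a given $k$, finds sets $S$ and $S'$ in the support of $\mu$ such that the $k$-th largest eigenvalue of $\sum_{j \in S} R_j$ is at most $\lambda_k+\epsilon$ and that of $\sum_{j \in S'} R_j$ is at least $\lambda_k-\epsilon$.
\endroster
\endproclaim

Let $A_1, \ldots, A_m$ be $d \times d$ positive semidefinite matrices, scaled so that their sum has norm at most 1. We split each $A_k$ into $d$ positive semidefinite summands of rank at most 1 and let $\mu$ choose one summand of each $A_k$ uniformly and independently. Then $d\lambda_1, \ldots, d\lambda_d$ are the roots of the mixed characteristic polynomial of $A_1, \ldots, A_m$, so we find all of them within an inverse polynomial error in quasi-polynomial time.

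Part (2) makes constructive any bound on the roots of (1.1.2). For example, suppose that $\sum_j v_j v_j^{\ast}=I$ and $v_j^{\ast} v_j \leq \alpha$ for all $j$. Using the root bound of \cite{M+15}, we find a partition of this sum into two parts, each of norm at most $(1/\sqrt{2}+\sqrt{\alpha})^2+\epsilon$. The algorithm is slower than those of \cite{EJ26} and \cite{J+26}, but on every instance it matches, up to $\epsilon$, what the method of interlacing families guarantees for that instance.

\proclaim{(1.8) Theorem} Let $H$ be a Suzuki - Fisher Hamiltonian on $n \geq 2$ qubits, with all coefficients at most $1$ in absolute value. Let $\beta \geq 0$ and let $N=n(1+\beta)/\epsilon$. A classical randomized algorithm approximates $\ln \tr e^{-\beta H}$ within an additive error $\epsilon$ in $N^{O(\ln N)}$ steps. Consequently, the smallest eigenvalue of $H$ can be approximated within an additive error $\epsilon$ in $(n/\epsilon)^{O(\ln (n/\epsilon))}$ steps.
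\endproclaim

There is no assumption on the interaction graph, and the fields $h_j^z$ may vanish. Hence the quantum speedup for the ground energy problem of \cite{B+26} is at most quasi-polynomial.

Section 2 contains two elementary lemmas. Theorems 1.3 and 1.4 are proved in Sections 3 and 4, Theorems 1.5 and 1.6 in Section 5, and Theorems 1.7 and 1.8 in Sections 6 and 7.

\head 2. Preliminaries \endhead

\subhead (2.1) Conventions \endsubhead For a vector $x$, we write $\|x\|=\max_j |x_j|$. For a matrix, $\| \cdot \|$ is the operator norm. The principal branch of the logarithm is denoted by $\Ln$.

If a polynomial $q$ of total degree at most $k$ has no zeros in the open unit polydisc and $0<\rho<1$, then
$$(1-\rho)^k \ \leq \ \left| {q(x) \over q(0)} \right| \ \leq \ (1+\rho)^k \quad \text{whenever} \quad \|x\| \leq \rho. \tag2.1.1$$
To see this, factor the univariate polynomial $u \mapsto q(ux/\rho)$, which has no zeros in ${\Bbb D}$, and set $u=\rho$.

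Suppose that a randomized algorithm approximates a complex number within $\eta/2$. We can run it $O(\ln (1/\kappa))$ times and take the medians of the real and of the imaginary parts. The result is within $\eta$ with probability at least $1-\kappa$. We refer to this as {\it amplification}.

The following lemma is the source of Theorem 1.3.

\proclaim{(2.2) Lemma} Let $0<r<1$ and suppose that
$$T(z,w)=a+bz+cw+dzw \ne 0 \quad \text{whenever} \quad |z|, |w| < 1/r.$$
Then $a+d \ne 0$, and the ${\Bbb R}$-linear map
$$\ell: {\Bbb C} \longrightarrow {\Bbb C}, \qquad \ell(\zeta)={b \zeta + c \overline{\zeta} \over a+d},$$
has the following properties:
\roster
\item $|\ell(\zeta)| \leq |\zeta|/(1-r)$ for all $\zeta$;
\item there is $\zeta_0$ with $|\zeta_0|=1$ such that $\ell(\zeta_0)$ is real and $-1< \ell(\zeta_0)<1$.
\endroster
\endproclaim

\demo{Proof} We have $a \ne 0$. The polynomials $T(z,0)$, $T(0,z)$ and $T(z,z)$ have no roots with $|z|<1/r$, and hence $|b|, |c| \leq r|a|$ and $|d| \leq r^2|a|$. Therefore, $|a+d| \geq (1-r^2)|a|>0$ and
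$${|b|+|c| \over |a+d|} \ \leq \ {2r \over 1-r^2} \ \leq \ {1 \over 1-r},$$
which proves (1).

We claim that $1+\ell(\xi) \ne 0$ if $|\xi| \leq 1$. On the unit circle, we have
$$1+\ell(\zeta)={T(\zeta, \overline{\zeta}) \over a+d}.$$
Hence the loop $\zeta \mapsto 1+\ell(\zeta)$ avoids $0$, and the homotopy $T(\tau \zeta, \tau \overline{\zeta})/(a+d)$, $0 \leq \tau \leq 1$, contracts it in ${\Bbb C} \setminus \{0\}$. Suppose that $1+\ell(\xi)=0$ for some $|\xi|<1$. Then the loop can be written as $\zeta \mapsto \ell(\zeta-\xi)$. If $\ell$ is invertible, its winding number about $0$ is $\pm 1$. If $\ell$ is not invertible, then $\xi+\ker \ell$ meets the unit circle and the loop passes through $0$. Both are impossible, and the claim follows.

Since $\Im \ell$ is a real linear functional on the plane, it vanishes at some $\zeta_0$ with $|\zeta_0|=1$. If $|\ell(\zeta_0)| \geq 1$, then $\xi=-\zeta_0/\ell(\zeta_0)$ contradicts the claim. This proves (2).
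\qed
\enddemo

The second lemma is a standard estimate for Lagrange extrapolation.

\proclaim{(2.3) Lemma} Let $P$ be a univariate polynomial of degree at most $2n$ with no zeros in ${\Bbb D}$, and let $L=\ln (P/P(0))$. Let $0<s<1$ and let $h>0$ satisfy $2h \leq s$ and $4h \leq 1-s$. For an integer $k \geq 1$, define
$$s_j=s-h-{jh \over k} \quad \text{and} \quad \gamma_j=\prod_{l \ne j} {s-s_l \over s_j-s_l} \quad \text{for} \quad j=0, \ldots, k.$$
Then
$$\Bigl| L(s)-\sum_{j=0}^k \gamma_j L(s_j) \Bigr| \ \leq \ n2^{-k} \quad \text{and} \quad \sum_{j=0}^k |\gamma_j| \ \leq \ 11^k.$$
\endproclaim

\demo{Proof} All nodes lie in $[0,s]$ and $|s-s_j| \leq 2h$. For $0 \leq u \leq s$, summing over the roots $\alpha$ of $P$, we get
$$\left|L^{(k+1)}(u)\right| = \Bigl| \sum_{\alpha} {k! \over (\alpha-u)^{k+1}} \Bigr| \ \leq \ {2n\, k! \over (1-s)^{k+1}}.$$
We apply the Lagrange remainder formula to the real functions $\Re \left(e^{i \phi} L\right)$, $\phi \in {\Bbb R}$. It bounds the error by $2n \left(2h/(1-s)\right)^{k+1} \leq n2^{-k}$. Moreover,
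$$\sum_{j=0}^k |\gamma_j| \ \leq \ \sum_{j=0}^k {(2h)^k \over (h/k)^k\, j!\, (k-j)!} = {(4k)^k \over k!} \ \leq \ (4e)^k \ \leq \ 11^k. \qed$$
\enddemo

\head 3. Proof of Theorem 1.3 \endhead

It is convenient to substitute $t=s^2$, so we define
$$Z_f(s)=F_f(s^2).$$
This is a polynomial in $s$ of degree at most $2n$. If $n=0$, then $f$ is a constant and $Z_f=f$.

Let $n \geq 1$ and fix $s$. For $z, w \in {\Bbb C}$, substitute $z_1=sz$ and $w_1=sw$ in $f$, and let $T(z,w)$ be the value at $s^2$ of the contraction of the resulting polynomial in $n-1$ pairs of variables. Explicitly,
$$T(z,w)=\sum_{S \subset \{2, \ldots, n\}} s^{2|S|} \left( a_{S,S} + sz\, a_{S \cup \{1\}, S} + sw\, a_{S, S \cup \{1\}} + s^2 zw\, a_{S \cup \{1\}, S \cup \{1\}} \right).$$
Thus $T(z,w)=a+bz+cw+dzw$, where $a+d=Z_f(s)$. For $|\zeta|=1$, let
$$f_{\zeta}(z_2, w_2, \ldots, z_n, w_n)=f\left(s \zeta, s \overline{\zeta}, z_2, w_2, \ldots, z_n, w_n\right).$$
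Then $Z_{f_{\zeta}}(s)=T(\zeta, \overline{\zeta})=Z_f(s)+b \zeta + c \overline{\zeta}$. In particular, for every multi-affine $f$ and every $\zeta$ on the unit circle,
$$Z_f(s)={1 \over 2} Z_{f_{\zeta}}(s) + {1 \over 2} Z_{f_{-\zeta}}(s). \tag3.0.1$$
If $f$ is stable and $|s|<1$, then $f_{\zeta}$ is stable.

\proclaim{(3.1) Lemma} Let $f$ be stable. Then $Z_f$ has no zeros in ${\Bbb D}$. If $n \geq 1$ and $0<s<1$, then
$$Z_{f_{\zeta}}(s)=\left(1+\ell(\zeta)\right) Z_f(s) \quad \text{for} \quad |\zeta|=1,$$
where $\ell$ is an ${\Bbb R}$-linear map with properties (1) and (2) of Lemma 2.2 for $r=s$.
\endproclaim

\demo{Proof} We use induction on $n$. The cases $n=0$ and $s=0$ are clear, so let $n \geq 1$ and $0<|s|<1$. If $|z|, |w|<1/|s|$, the substitution $z_1=sz$, $w_1=sw$ gives a stable polynomial, so $T(z,w) \ne 0$ by the induction hypothesis. Both statements now follow from Lemma 2.2 with $r=|s|$.
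\qed
\enddemo

\subhead (3.2) Proof of Theorem 1.3 \endsubhead Let $s=\sqrt{t}$. We again use induction on $n$, the case $n=0$ being trivial. By Lemma 3.1, there is $\zeta$ on the unit circle such that $Z_{f_{\zeta}}(s)$ and $Z_{f_{-\zeta}}(s)$ are both positive multiples of $Z_f(s)$. Let ${\Cal P}_+$ and ${\Cal P}_-$ be the sets that the induction hypothesis provides for $f_{\zeta}$ and $f_{-\zeta}$, and let
$${\Cal P}=\left( \left\{ (s\zeta, s \overline{\zeta}) \right\} \times {\Cal P}_+ \right) \cup \left( \left\{ (-s\zeta, -s \overline{\zeta}) \right\} \times {\Cal P}_- \right).$$
All values of $f$ on ${\Cal P}$ are positive multiples of $Z_f(s)$. The formula for $F_g(t)$ follows from (3.0.1), applied to $g$, and the induction hypothesis.
\qed

\head 4. Proof of Theorem 1.4 \endhead

We may assume that $n \geq 2$. We keep $n$ fixed and consider stable polynomials in at most $n$ pairs of variables. For such a polynomial, let
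$$L_f(s)=\ln {Z_f(s) \over f(0)} \quad \text{for} \quad s \in {\Bbb D}, \quad \text{where} \quad L_f(0)=0.$$
An {\it $s$-scheme of cost $K$} is a randomized algorithm which, for every such $f$ and every $\epsilon$, approximates $L_f(s)$ within $\epsilon$ in at most $K\epsilon^{-3}$ steps. An oracle for $f$ also serves as an oracle for any polynomial obtained from $f$ by fixing some variables.

We start with small $s$. Here we run a Gibbs sampler for a complex weight, moving each coordinate into the complex plane so that its conditional weight becomes a probability density. Deforming the contour is a familiar remedy for the sign problem in physics, see \cite{A+22}. In our situation, convergence follows from Cauchy's estimate.

\proclaim{(4.1) Lemma} For $0 \leq s \leq 1/300$, there is an $s$-scheme of cost $n^{O(1)}$.
\endproclaim

\demo{Proof} Let $f'$ be obtained from $f$ by setting the last pair of variables to $0$. We show how to approximate $L_{f'}(s)-L_f(s)$ within $\epsilon$ in $n^{O(1)} \epsilon^{-3}$ steps. This suffices: $-L_f(s)$ is a sum of at most $n$ such differences, and by amplification we can find each within $\epsilon/n$ with failure probability at most $1/(4n)$. To simplify notation, we assume that $f$ has exactly $n$ pairs of variables.

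Let
$$G(x_1, \ldots, x_n)=f(sx_1, 3sx_1, \ldots, sx_n, 3sx_n).$$
Then $G(x) \ne 0$ for $\|x\|<100$. The averages of $x_j$ and $3x_j^2$ over $[-1,1]$ are $0$ and $1$, so $Z_f(s)$ is the average of $G$ over the cube $C=[-1,1]^n$. Let $\Omega=\{x \in {\Bbb C}^n: \|x\|<6\}$. For a function $\phi$ holomorphic in $\Omega$, we define
$$\langle \phi \rangle = {\int_C \phi\, G \, dx \over \int_C G \, dx}.$$
Applying (2.1.1) to $f$ and to $Z_f$, we get
$$|\langle \phi \rangle| \ \leq \ \left({1.01 \over 0.99}\right)^{2n} \max_C |\phi| \ \leq \ 2^n \max_C |\phi|. \tag4.1.1$$

{\it Updating a coordinate.} Let $x \in \Omega$. As a function of $y=x_j$, the polynomial $G$ is a non-zero multiple of $1+ay+by^2$, where $|a| \leq 0.02$ and $|b| \leq 10^{-4}$. The coefficients $a$ and $b$ are holomorphic in the other coordinates and can be found from three values of $G$. Let
$$\psi(y)=y+(y^2-1)\, {a/2+by/3 \over 1+b/3}, \quad \text{so that} \quad \psi'(y)={1+ay+by^2 \over 1+b/3}.$$
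For $|y| \leq 2$ we have $|\psi(y)-y|<0.1$. By Rouch\'e's theorem, for each $u \in [-1,1]$ the equation $\psi(y)=u$ has exactly one root $y(u)$ with $|y|<2$, and this root is simple. Hence $y(u)$ depends analytically on $u$ and holomorphically on $x$. Also, $y(\pm 1)=\pm 1$.

To {\it update} the $j$-th coordinate, we choose $u \in [-1,1]$ uniformly and replace $x_j$ by $y(u)$. As the equation has degree at most 3, this takes $O(1)$ steps. Let $(P_j \phi)(x)$ be the expected value of $\phi$ after the update. Suppressing the other coordinates, we substitute $u=\psi(y)$ and use Cauchy's theorem to move the path of integration back to the interval:
$$P_j \phi={1 \over 2} \int_{-1}^1 \phi(y(u)) \, du={1 \over 2} \int_{-1}^1 \phi(y) \psi'(y) \, dy = {\int_{-1}^1 \phi\, G \, dx_j \over \int_{-1}^1 G \, dx_j}.$$
Thus $P_j \phi$ is holomorphic in $\Omega$, does not depend on $x_j$, and satisfies
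$$\langle P_j \phi \rangle = \langle \phi \rangle. \tag4.1.2$$

{\it Convergence.} A {\it sweep} updates the coordinates $1, \ldots, n$ in turn. Once the random numbers are fixed, a sweep is a holomorphic map from $\Omega$ into $\{\|x\|<2\}$. By Cauchy's estimate on discs of radius 4, it is $(1/2)$-Lipschitz on the convex set $\{\|x\| \leq 2\}$. Let $X_k(x)$ be the result of $k$ sweeps started at $x$, with the same random numbers for all $x$. Then
$$\|X_k(x)-X_k(0)\| \ \leq \ 2^{-k} \quad \text{for} \quad x \in C. \tag4.1.3$$
We now choose
$$\phi(x)={G(x_1, \ldots, x_{n-1}, 0) \over G(x_1, \ldots, x_n)}={1 \over 1+ax_n+bx_n^2}, \quad \text{for which} \quad \langle \phi \rangle={Z_{f'}(s) \over Z_f(s)}.$$
We have $|\phi-1| \leq 1/7$ in $\Omega$, so by Cauchy's estimate $\phi$ is 1-Lipschitz on $\{\|x\| \leq 2\}$. Let $\phi_k(x)=\EE \phi(X_k(x))$. By (4.1.2), we have $\langle \phi_k \rangle=\langle \phi \rangle$. Hence (4.1.1) and (4.1.3) give
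$$\left| \langle \phi \rangle - \phi_k(0) \right| = \left| \left\langle \phi_k-\phi_k(0) \right\rangle \right| \ \leq \ 2^{n-k}.$$
Letting $k \to \infty$, we see that $|\langle \phi \rangle -1| \leq 1/7$. This holds for every $s \in [0, 1/300]$, so by continuity $L_{f'}(s)-L_f(s)=\Ln \langle \phi \rangle$.

Take $k=n+\lceil \log_2 (4/\epsilon) \rceil$. By Chebyshev's inequality, the average of $O(\epsilon^{-2})$ independent copies of $\phi(X_k(0))$ is within $\epsilon/2$ of $\langle \phi \rangle$ with probability at least $3/4$. Since $\Ln$ is 2-Lipschitz on the disc $|z-1| \leq 1/7$, the principal logarithm of the average is the required approximation.
\qed
\enddemo

The next lemma restores accuracy. For sums of non-negative terms, the principle that rough approximations for all subproblems yield an accurate one goes back to Sinclair and Jerrum \cite{SJ89}, and the estimator we use is Knuth's \cite{Kn75}. Lemma 3.1 is what makes them work for complex terms.

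\proclaim{(4.2) Lemma} Let $0<s<1$. Suppose that a randomized algorithm approximates $L_f(s)$ within $1/(2n)$ in $K$ steps, for every stable $f$ in at most $n$ pairs of variables. Then there is an $s$-scheme of cost $\left(n/(1-s)\right)^{O(1)} K$.
\endproclaim

\demo{Proof} By a {\it rough estimate} we mean the output of the amplified algorithm. It is within $1/n$ of the true value with probability at least $1-\kappa$, where $\kappa$ is chosen below. Let ${\Cal N}=-{\Cal N}$ be a set of $O(n/(1-s))$ points on the unit circle such that every point of the circle is within distance $(1-s)/n$ of ${\Cal N}$.

{\it One step.} Let $g$ be a stable polynomial in at least one pair of variables. For each $\zeta \in {\Cal N}$, we obtain a rough estimate $\widetilde{L}_{\zeta}$ of $L_{g_{\zeta}}(s)$ and set
$$m_{\zeta}=\left| g_{\zeta}(0) \exp \widetilde{L}_{\zeta} \right| >0.$$
We select $\zeta \in {\Cal N}$ that minimizes $m_{\zeta}+m_{-\zeta}$. We then choose $\xi \in \{\zeta, -\zeta\}$ at random, with probability
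$$q={m_{\xi} \over m_{\zeta}+m_{-\zeta}},$$
and pass from $g$ to $g_{\xi}$. Whatever the rough estimates are, (3.0.1) shows that the expectation over the choice of $\xi$ satisfies
$$\EE {Z_{g_{\xi}}(s) \over 2q}=Z_g(s). \tag4.2.1$$

Suppose that all rough estimates are within $1/n$. Then each $m_{\zeta}$ is within a factor of $e^{1/n}$ of $|Z_{g_{\zeta}}(s)|$. Let $\ell$ and $\zeta_0$ be given by Lemma 3.1 for $g$, and let $\zeta_1 \in {\Cal N}$ be a point nearest to $\zeta_0$. Then $|\ell(\zeta_1)-\ell(\zeta_0)| \leq 1/n$ and $|1+\ell(\zeta_0)|+|1-\ell(\zeta_0)|=2$. Therefore,
$${m_{\zeta}+m_{-\zeta} \over 2} \ \leq \ {m_{\zeta_1}+m_{-\zeta_1} \over 2} \ \leq \ e^{1/n} \left(1+{1 \over n}\right) |Z_g(s)|,$$
and for either choice of $\xi$,
$$\left| {Z_{g_{\xi}}(s) \over 2q} \right| = {|Z_{g_{\xi}}(s)| \over m_{\xi}} \cdot {m_{\zeta}+m_{-\zeta} \over 2} \ \leq \ e^{3/n} |Z_g(s)|. \tag4.2.2$$

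{\it The estimator.} Starting with $f$, we repeat this step until no variables are left. What remains is a constant, namely a value of $f$, which we get from the oracle. Let $X$ be this value divided by the product of the numbers $2q$ over all steps. Let $Y$ be the average of $M=\lceil 32 e^6 \epsilon^{-2} \rceil$ independent copies of $X$. We obtain one more rough estimate $\widetilde{L}$, this time of $L_f(s)$, and output
$$\widetilde{L}+\Ln {Y \over f(0) \exp \widetilde{L}} \tag4.2.3$$
(or $0$, if $Y=0$). We use at most $Q=1+Mn|{\Cal N}|$ rough estimates, and we choose $\kappa=1/(8Q)$. The number of steps is
$$\left({n \over 1-s}\right)^{O(1)} K \epsilon^{-2} \ln (2/\epsilon),$$
which is within the stated bound.

{\it The error.} Consider an ideal process, in which every rough estimate that errs by more than $1/n$ is replaced by the true value. The ideal and the actual processes coincide with probability at least $7/8$. In the ideal process, applying (4.2.1) and (4.2.2) at most $n$ times, we get
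$$\EE X=Z_f(s) \quad \text{and} \quad |X| \ \leq \ e^3 |Z_f(s)|.$$
By Chebyshev's inequality, with probability at least $7/8$ we have $Y=(1+\theta)Z_f(s)$ with $|\theta| \leq \epsilon/2$. In that case $|\Ln (1+\theta)| \leq \epsilon$. Since also $|L_f(s)-\widetilde{L}| \leq 1/2$, the principal logarithm in (4.2.3) is equal to $L_f(s)-\widetilde{L}+\Ln(1+\theta)$. Hence the output is within $\epsilon$ of $L_f(s)$ with probability at least $3/4$.
\qed
\enddemo

\subhead (4.3) Proof of Theorem 1.4 \endsubhead Define $r_0<r_1< \ldots$ by
$$1-r_l={299 \over 300} \left({600 \over 601}\right)^l.$$
We show by induction on $l$ that for all $0 \leq s \leq \min\{r_l,\ 1-\delta/2\}$ there is an $s$-scheme of cost $K_l=(n/\delta)^{c(l+1)}$, where $c$ is an absolute constant. For $l=0$, this is Lemma 4.1.

Suppose that the statement holds for $l$, and let $r_l<s \leq \min\{r_{l+1},\ 1-\delta/2\}$. We apply Lemma 2.3 to $P=Z_f$, with
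$$h={1-s \over 600} \quad \text{and} \quad k=\lceil \log_2 (4n^2) \rceil.$$
Its conditions hold because $s>1/300$. The nodes satisfy
$$1-s_j \ \geq \ {601 \over 600}(1-s) \ \geq \ 1-r_l,$$
so they lie in $[0,r_l]$. Using the $s_j$-schemes and amplification, we approximate each $L_f(s_j)$ within $11^{-k}/(4n)=n^{-O(1)}$, with failure probability at most $1/(4k+4)$. By Lemma 2.3, the linear combination of these approximations with the coefficients $\gamma_j$ is within $1/(2n)$ of $L_f(s)$ with probability at least $3/4$.

This takes $n^{O(1)} K_l$ steps and works for every stable $f$ in at most $n$ pairs of variables. (When it is applied to a polynomial $g_{\zeta}$ from Lemma 4.2, the variables already fixed keep their values, and only the parameter of the remaining contraction changes.) Lemma 4.2 now gives an $s$-scheme of cost $(n/\delta)^{O(1)} K_l$. This is at most $K_{l+1}$ if $c$ is large enough, which completes the induction.

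Let $s=1-\delta/2$. Then $s \leq r_l$ for some $l=O(\ln (1/\delta))$, so there is an $s$-scheme of cost $(n/\delta)^{O(\ln (1/\delta))}$. Given $f$ and $t$ as in the theorem, let $g$ be obtained from $f$ by multiplying each variable $w_j$ by $t/s^2$. Since $|t| \leq 1-\delta \leq s^2$, the polynomial $g$ is stable, and $L_g(s)=\ln \bigl(F_f(t)/F_f(0)\bigr)$. We apply the scheme to $g$.
\qed

\subhead (4.4) Precision \endsubhead Suppose that the input is rational and that $f$ can be evaluated at complex rational points in polynomial time. We take ${\Cal N}$ to consist of rational points of the circle. Then the nodes $s_j$ and the substituted values $s\zeta$ and $s\overline{\zeta}$ are rational numbers of polynomial size, and (3.0.1) holds exactly. The numbers $m_{\zeta}$ may be rounded, with relative error $1/n$, before $q$ is formed. This preserves (4.2.1) and changes only the constant in (4.2.2). Random choices with rational probabilities are simulated by random bits up to a negligible error, and logarithms are needed only within $\epsilon n^{-O(1)}$.

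In Lemma 4.1, we discretize $u$ and find $y(u)$ by iterating the contraction $y \mapsto y-\psi(y)+u$ of the disc $|y| \leq 2$. Suppose that errors $v_1, \ldots, v_n$ are added to the updates of a sweep. For $\|v\|<1$, the result is a holomorphic function of $v$ bounded by 3, so small errors change it by $O(\|v\|)$. Since sweeps are $(1/2)$-Lipschitz, the errors do not accumulate. Thus polynomially many digits suffice throughout.

\head 5. Proofs of Theorems 1.5 and 1.6 \endhead

\subhead (5.1) Proof of Theorem 1.5 \endsubhead We use the fact that random polynomials are nearly flat on the torus, as in the Kahane - Salem - Zygmund inequality \cite{Ka85}.

Suppose that on the input $f \equiv 1$ the algorithm makes at most $2^{n-1}$ evaluations. Let $V$ be the space of multi-affine polynomials $h(z)=\sum_S h_S z^S$ that vanish at the $z$-part of every point queried, so that $\dim V \geq 2^{n-1} \geq 8$. Let $h$ be a standard complex Gaussian vector in $V$, with respect to the Euclidean norm of the coefficients. The sum $\sum_S |h_S|^2$ has mean and variance $\dim V$, so by Chebyshev's inequality it is at least $2^{n-2}$ with probability at least $1/2$.

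Let $M$ be the maximum of $|h|$ on the closed unit polydisc. It is attained on the torus. Since $h$ is multi-affine, $|\partial h/\partial z_j| \leq M$ on the polydisc. Hence $|h(z)| \geq (1-\pi/7)M \geq M/2$ at some point $z$ whose coordinates are roots of unity of degree $7n$. At each of the $(7n)^n$ such points, $h(z)$ is a complex Gaussian variable of variance at most $2^n$. Let $\lambda=n \ln (7n)+2$. By the union bound, $M^2 \leq 2^{n+2} \lambda$ with probability at least $1-e^{-2}$.

Fix $h$ satisfying both estimates, let $\overline{h}$ be the polynomial with conjugate coefficients, and let
$$f=1+{h(z)\, \overline{h}(w) \over 2M^2}.$$
Then $f$ is stable and equals 1 at every point queried, so the algorithm gives the same answer for $f$ as for the constant 1. However, for $t=1-1/n$ we have $t^n \geq 1/4$ and
$$F_f(t)=1+{1 \over 2M^2} \sum_S |h_S|^2 t^{|S|} \ \geq \ 1+{1 \over 128 \lambda}.$$
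If $c$ is small enough, the answer is wrong on one of the two inputs.
\qed

\subhead (5.2) Proof of Theorem 1.6 \endsubhead Let $t=1-\delta/m$, so that $t^m \geq 1-\delta$. The polynomial
$$f=\prod_{k=1}^m f_k(z_{k1}, \ldots, z_{kn}) \prod_{j=1}^n \left(1+x_j t^{-m} w_{1j} \cdots w_{mj} \right)$$
in $mn$ pairs of variables $(z_{kj}, w_{kj})$ is stable. The monomials of the second product correspond to the sets $\{1, \ldots, m\} \times S$ and have coefficients $x^S t^{-m|S|}$. Hence $F_f(t)=\left(f_1 \ast \cdots \ast f_m\right)(x)$, and we apply Theorem 1.4.

To obtain (1.1.1), we choose
$$f_1(z)= \ldots = f_m(z)=\det \left(I+{\operatorname{diag}(z) B \over 1-\delta} \right)=\sum_S {\det B_S \over (1-\delta)^{|S|}}\, z^S$$
and $x_1= \ldots =x_n=(1-\delta)^m$. As in \cite{Ba19}, the determinant is stable, because for $z \in {\Bbb D}^n$ the matrix added to $I$ has norm less than 1.
\qed

\head 6. Proof of Theorem 1.7 \endhead

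First, we write the expected characteristic polynomial as a contraction.

\proclaim{(6.1) Lemma} Under the conditions of Theorem 1.7, the roots of $p$ lie in $[0,1]$. For $-1 \leq x \leq 2$ and $0<\eta \leq 1/2$, a randomized algorithm approximates $p(x+i\eta)$ within a relative error $0.01$ in $(nd/\eta)^{O(\ln (1/\eta))}$ steps.
\endproclaim

\demo{Proof} Let $\omega \in {\Bbb C}$ and let $0<\gamma \leq \Re \omega$. Define
$$\split A(y)&=\det \Bigl( \omega I+\sum_{j=1}^n y_j R_j \Bigr)=\sum_T A_T\, y^T, \\ G(y)&=g(\omega+y_1, \ldots, \omega+y_n)=\sum_T G_T\, y^T. \endsplit$$
Both polynomials are multi-affine, the first because each $R_j$ has rank at most 1. Neither vanishes when $\Re y_1, \ldots, \Re y_n>-\gamma$. For $G$, this is the strong Rayleigh property. For $A$, it holds because the Hermitian part of the matrix is then positive definite. Since $G_T=\sum_{S \supset T} \mu(S)\, \omega^{m-|T|}$, we have
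$$\sum_T A_T G_T=\omega^m \sum_S \mu(S) \det \Bigl( \omega I+\omega^{-1} \sum_{j \in S} R_j \Bigr)=(-1)^d \omega^{m-d}\, p\left(-\omega^2\right). \tag6.1.1$$

Let $\rho=1/(1+\gamma)$. The map
$$z \longmapsto y(z)={\rho-z/\rho \over 1+z}$$
takes ${\Bbb D}$ onto the half-plane $\Re y>-(\rho^{-1}-\rho)/2$, which is contained in $\Re y>-\gamma$. Hence
$$f=A\bigl(y(z_1), \ldots, y(z_n)\bigr)\, G\bigl(y(w_1), \ldots, y(w_n)\bigr) \prod_{j=1}^n (1+z_j)(1+w_j)$$
is a stable polynomial. In one variable, the substitution turns $a+by$ into $(a+\rho b)+(a-b/\rho)z$, and
$$(a+\rho b)(a'+\rho b')+\rho^2 (a-b/\rho)(a'-b'/\rho)=(1+\rho^2)(aa'+bb').$$
By bilinearity, we can apply this identity to each pair of variables. Together with (6.1.1), it gives
$$F_f\left(\rho^2\right)=(1+\rho^2)^n (-1)^d \omega^{m-d}\, p\left(-\omega^2\right).$$
By Lemma 3.1, we have $p(-\omega^2) \ne 0$ whenever $\Re \omega>0$, so the roots of $p$ are real and non-negative. They do not exceed 1, since every determinant in (1.1.2) is positive for $x>1$.

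Now choose $\omega$ with $\Re \omega>0$ and $-\omega^2=x+i\eta$. Then $|\omega| \leq 2$ and $2\, \Re \omega\, |\Im \omega|=\eta$, so we can take $\gamma=\eta/4$. Then $1-\rho^2 \geq \eta/8$. The algorithm of Theorem 1.4 evaluates $f$ only in the open polydisc, where each evaluation requires one determinant and one value of $g$. The lemma follows.
\qed
\enddemo

In the bit model, we replace $\omega$ by a nearby rational number. This is harmless, since $|p'/p| \leq 2d/\eta$ at distance at least $\eta/2$ from the real axis.

\subhead (6.2) Proof of Part (1) \endsubhead Let $\eta=\epsilon/(4d)$. For real $x$, define
$$\Theta(x)=\sum_{k=1}^d \arg \left(x-\lambda_k+i\eta\right),$$
where each argument is taken in $(0, \pi)$. Since $p$ is monic, $\Theta(x)$ is an argument of $p(x+i\eta)$. Moreover, $|\Theta'(x)| \leq d/\eta$ and $0<\Theta(2) \leq d\eta<1$.

Choose a grid $2=x_0>x_1> \ldots >x_l=-1$ with steps at most $\eta/d$ and $l=O(d/\eta)$. By Lemma 6.1 and amplification, we find all $\Theta(x_j)$ modulo $2\pi$ within $0.1$. Consecutive values differ by at most 1. Hence, starting from $x_0$ and always taking the nearest representative, we recover the numbers $\Theta(x_j)$ themselves within $0.1$. In particular, we get numbers $\theta_j$ with $|\theta_j-\Theta(x_j)/\pi| \leq 0.1$.

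A root that is at most $x-\epsilon$ contributes at most $\eta/\epsilon=1/(4d)$ to $\Theta(x)$, and a root that is at least $x+\epsilon$ contributes at least $\pi-1/(4d)$. Therefore,
$$\aligned \lambda_k \leq x-\epsilon \quad &\text{implies} \quad \Theta(x)/\pi \leq k-0.9, \\ \lambda_k \geq x+\epsilon \quad &\text{implies} \quad \Theta(x)/\pi \geq k-0.1. \endaligned \tag6.2.1$$
It follows that $\theta_0<k-1/2<\theta_l$. Choose $j$ with $\theta_{j-1} \leq k-1/2<\theta_j$. By (6.2.1), we have $x_j-\epsilon<\lambda_k<x_{j-1}+\epsilon$, so $x_j$ is within $2\epsilon$ of $\lambda_k$. It remains to replace $\epsilon$ by $\epsilon/2$.
\qed

\subhead (6.3) Proof of Part (2) \endsubhead We follow the rounding procedure of \cite{M+15} and \cite{AO14}. Suppose that the event $j \in S$ has probability $\tau_0$ with $0<\tau_0<1$. Let $\mu_0$ and $\mu_1$ be $\mu$ conditioned on $j \notin S$ and on $j \in S$ respectively, and let $\mu_{\tau}=(1-\tau)\mu_0+\tau \mu_1$, so that $\mu=\mu_{\tau_0}$. For $0<\tau<1$, the generating polynomial of $\mu_{\tau}$ is obtained from $g$ by multiplying $u_j$ by a positive number and normalizing. Hence $\mu_{\tau}$ is strongly Rayleigh. By Hurwitz's theorem, so are $\mu_0$ and $\mu_1$.

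The corresponding polynomials $p_{\tau}=(1-\tau)p_0+\tau p_1$ have real roots, and the $k$-th largest root $\lambda_k(\tau)$ is continuous in $\tau$. We claim that $\lambda_k(\tau_0)$ lies between $\lambda_k(0)$ and $\lambda_k(1)$. Otherwise, the function $\lambda_k(\tau)$ takes every value $x$ in some open interval at least twice. The affine function $\tau \mapsto p_{\tau}(x)$ then vanishes identically for all such $x$, which is impossible.

We now treat $j=1, \ldots, n$ in turn. If the event $j \in S$ has probability 0 or 1 under the current distribution, we go on to the next $j$. Otherwise, by Part (1) and amplification, we approximate $\lambda_k(0)$ and $\lambda_k(1)$ within $\epsilon/(2n)$ and replace the current distribution by the conditional one with the smaller estimate. The $k$-th root increases by at most $\epsilon/n$. At the end, the distribution is concentrated on one set $S$, and its polynomial is the characteristic polynomial of $\sum_{j \in S} R_j$. Hence $S$ is as required. To find $S'$, we choose the larger estimate each time.

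It remains to supply oracles for the conditional distributions. To condition on $S \cap T_0=\emptyset$ and $T_1 \subset S$, we substitute $u_j=0$ for $j \in T_0$ and $vu_j$ for $j \in T_1$ in $g$, and extract the coefficient of $v^{|T_1|}$ by interpolation from at most $n+1$ values. The value of this coefficient at $u=(1, \ldots, 1)$ is the probability of the event, and we divide by it.
\qed

\head 7. Proof of Theorem 1.8 \endhead

We index the rows and columns of an operator $U$ on two qubits by the subsets of $\{1,2\}$, where a subset lists the qubits on which $\sigma^z=-1$. We call $U$ {\it stable} if the polynomial $\sum_{S,T} U_{S,T}\, z^S w^T$ in four variables is stable. We need the two-qubit case of the theorem of Suzuki and Fisher \cite{SF71}. For the statement in the generality of (1.1.3), see Fact 3 of \cite{B+26}, and for a proof, see also \cite{W+26}.

\proclaim{(7.1) Theorem} If $H$ is a Suzuki - Fisher Hamiltonian on two qubits, then $e^{-H}$ is stable.
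\endproclaim

\subhead (7.2) Proof of Theorem 1.8 \endsubhead We write $\beta H=H_1+ \ldots +H_m$, with one term for each pair of qubits and one for each qubit, so that $m \leq n^2$. A one-qubit term is regarded as acting trivially on some second qubit. Thus each $H_k$ is a Suzuki - Fisher Hamiltonian on two qubits, and $\|H_k\| \leq \Lambda$, where $\Lambda=5(1+\beta)$. For a sufficiently large absolute constant $c$, let
$$r=\left\lceil {c\, m^2 \Lambda^2 \over \epsilon} \right\rceil, \quad \tau={1 \over 2r}, \quad \rho=1-\tau^2 \quad \text{and} \quad D=\operatorname{diag}(1, \rho) \otimes \operatorname{diag}(1, \rho).$$

The constant term of the polynomial of $e^{-\tau H_k}$ is at least $1/2$. By Theorem 7.1 and (2.1.1), the polynomial of $De^{-\tau H_k}D$ has absolute value at least $\tau^8/2$ on the closed unit polydisc. Let $V_k$ be a rational Hermitian matrix whose entries are within $\tau^8/100$ of those of $De^{-\tau H_k}D$. As there are 16 entries, $V_k$ is stable.

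Let $U_k=DV_kD$, extended by the identity on the other $n-2$ qubits. In the operator norm, $U_k=I-\tau H_k+O(\Lambda^2 \tau^2)$. Since $m\Lambda \tau$ is small, the Hermitian operator
$$W=U_m \cdots U_1 U_1 \cdots U_m=I-2\tau \beta H+O\left(m^2 \Lambda^2 \tau^2\right)$$
is positive definite, and $\ln W=-2\tau \beta H+O(m^2 \Lambda^2 \tau^2)$. Consequently, $W^r=\exp (-\beta H+E)$, where $E$ is Hermitian and $\|E\|=O(m^2 \Lambda^2/r) \leq \epsilon/2$. By Weyl's inequality for eigenvalues,
$$\left| \ln \tr W^r - \ln \tr e^{-\beta H} \right| \ \leq \ {\epsilon \over 2}. \tag7.2.1$$

We now write $\tr W^r$ as a contraction. The operator $W^r$ is a product of $2mr$ factors $U_k$, and every qubit is acted on by some of them. For each factor and each of its two qubits, we join the corresponding column index by an edge to the row index of the cyclically next factor acting on that qubit. There are $4mr$ edges. The trace is the sum, over all assignments of 0 and 1 to the edges, of the product of the corresponding matrix entries.

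For each edge $e$, we attach a variable $z_e$ to its row end and a variable $w_e$ to its column end. Let $f$ be the product, over all $2mr$ factors, of the polynomials of the matrices $V_k$ in these variables. The polynomials have disjoint sets of variables, so $f$ is stable. The matrices $D$ contribute $\rho$ at both ends of each edge that is assigned 1, and hence
$$\tr W^r=F_f\left(\rho^2\right).$$
We apply Theorem 1.4 with $\delta=\tau^2$ and error $\epsilon/2$, take the real part of the result, and add $\ln |f(0)|$. By (7.2.1), we obtain $\ln \tr e^{-\beta H}$ within $\epsilon$. Both $4mr$ and $1/\delta$ are bounded by $N^{O(1)}$, so the number of steps is $N^{O(\ln N)}$.

Finally, if $\lambda$ is the smallest eigenvalue of $H$, then $e^{-\beta \lambda} \leq \tr e^{-\beta H} \leq 2^n e^{-\beta \lambda}$. For $\beta=2n/\epsilon$, the number $-\beta^{-1} \ln \tr e^{-\beta H}$ is therefore within $\epsilon/2$ of $\lambda$, and the second statement follows.
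\qed

\head References \endhead

\noindent [A+22] A. Alexandru, G. Ba\c{s}ar, P.F. Bedaque and N.C. Warrington, {\it Complex paths around the sign problem}, Reviews of Modern Physics {\bf 94} (2022), 015006.
\smallskip
\noindent [AO14] N. Anari and S. Oveis Gharan, {\it The Kadison-Singer problem for strongly Rayleigh measures and applications to asymmetric TSP}, preprint arXiv:1412.1143 (2014).
\smallskip
\noindent [A+18] N. Anari, S. Oveis Gharan, A. Saberi and N. Srivastava, {\it Approximating the largest root and applications to interlacing families}, Proceedings of SODA 2018, 1015--1028.
\smallskip
\noindent [As70] T. Asano, {\it Theorems on the partition functions of the Heisenberg ferromagnets}, Journal of the Physical Society of Japan {\bf 29} (1970), 350--359.
\smallskip
\noindent [Ba16] A. Barvinok, {\it Combinatorics and Complexity of Partition Functions}, Springer, 2016.
\smallskip
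\noindent [Ba19] A. Barvinok, {\it Stability and complexity of mixed discriminants}, arXiv preprint (2018), version of April 2019.
\smallskip
\noindent [BG17] S. Bravyi and D. Gosset, {\it Polynomial-time classical simulation of quantum ferromagnets}, Physical Review Letters {\bf 119} (2017), 100503.
\smallskip
\noindent [B+26] S. Bravyi, D. Gosset, Y. Liu and B. Wong, {\it Efficient quantum algorithm for Heisenberg spin systems}, preprint arXiv:2607.14401 (2026).
\smallskip
\noindent [B+22] P. Buys, A. Galanis, V. Patel and G. Regts, {\it Lee-Yang zeros and the complexity of the ferromagnetic Ising model on bounded-degree graphs}, Forum of Mathematics, Sigma {\bf 10} (2022), e7.
\smallskip
\noindent [CL26] X. Chen and K. Liu, {\it An FPRAS for counting common bases of two matroids}, preprint arXiv:2610.06724 (2026).
\smallskip
\noindent [EJ26] E. Ezeunala and H. Jiang, {\it Kadison-Singer in deterministic polynomial time}, preprint arXiv:2609.17266 (2026).
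\smallskip
\noindent [H+20] A.W. Harrow, S. Mehraban and M. Soleimanifar, {\it Classical algorithms, correlation decay, and complex zeros of partition functions of quantum many-body systems}, Proceedings of STOC 2020.
\smallskip
\noindent [Ho26] J. Hofgard, {\it The geometry of Lee-Yang tensors}, preprint arXiv:2610.09485 (2026).
\smallskip
\noindent [J+26] A. Jadbabaie, A. Saberi and S. Sra, {\it Kadison-Singer partitions and Bilu-Linial graph signings in polynomial time}, preprint arXiv:2609.23855 (2026).
\smallskip
\noindent [JS93] M. Jerrum and A. Sinclair, {\it Polynomial-time approximation algorithms for the Ising model}, SIAM Journal on Computing {\bf 22} (1993), 1087--1116.
\smallskip
\noindent [Ka85] J.-P. Kahane, {\it Some Random Series of Functions}, second edition, Cambridge University Press, 1985.
\smallskip
\noindent [Kn75] D.E. Knuth, {\it Estimating the efficiency of backtrack programs}, Mathematics of Computation {\bf 29} (1975), 121--136.
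\smallskip
\noindent [L+19] J. Liu, A. Sinclair and P. Srivastava, {\it The Ising partition function: zeros and deterministic approximation}, Journal of Statistical Physics {\bf 174} (2019), 287--315.
\smallskip
\noindent [M+15] A.W. Marcus, D.A. Spielman and N. Srivastava, {\it Interlacing families II: Mixed characteristic polynomials and the Kadison-Singer problem}, Annals of Mathematics {\bf 182} (2015), 327--350.
\smallskip
\noindent [PR17] V. Patel and G. Regts, {\it Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials}, SIAM Journal on Computing {\bf 46} (2017), 1893--1919.
\smallskip
\noindent [RT26] C. Rayudu and J. Takahashi, {\it Spectral gap of Lee-Yang Hamiltonians}, preprint arXiv:2607.10765 (2026).
\smallskip
\noindent [Ru71] D. Ruelle, {\it Extension of the Lee-Yang circle theorem}, Physical Review Letters {\bf 26} (1971), 303--304.
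\smallskip
\noindent [SJ89] A. Sinclair and M. Jerrum, {\it Approximate counting, uniform generation and rapidly mixing Markov chains}, Information and Computation {\bf 82} (1989), 93--133.
\smallskip
\noindent [SF71] M. Suzuki and M.E. Fisher, {\it Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models}, Journal of Mathematical Physics {\bf 12} (1971), 235--246.
\smallskip
\noindent [W+26] B. Wong, S. Bravyi, D. Gosset and Y. Liu, {\it Lee-Yang tensors and Hamiltonian complexity}, preprint arXiv:2602.03605 (2026).

\enddocument
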